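\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\setlist{itemsep=0.25em,topsep=0.5em}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
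\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\ii}{\mathrm{i}}

\title{Complex hyperbolic cone metrics\\ and periods of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let \(X\) be a normal projective variety of dimension \(n\ge2\). Let \(g\) be a K\"ahler metric of constant negative holomorphic sectional curvature on \(X\), with cone angles \(2\pi\beta_i\) along the components of a divisor, where \(\beta_i\in(0,1)\cap\Q\). Nothing is assumed in codimension two. We prove that the developing map of \(g\) is given by the periods of a holomorphic \(1\)-form on a family of abelian varieties. In particular, every lattice in \(\SU(n,1)\) with \(n\ge2\), arithmetic or not, virtually has a modular embedding, and Simpson's motivicity conjecture holds for its standard representation.
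\end{abstract}

\section{Introduction}\label{sec:intro}

Let \(X\) be a normal complex projective variety of dimension \(n\ge2\), and let \(D=D_1+\dots+D_N\) be a reduced divisor, possibly empty. Let \(Z\subset X\) be a Zariski closed subset of codimension at least two that contains the singular loci of \(X\) and \(D\). Put
\[
  X^\circ=X\setminus Z,\qquad U=X^\circ\setminus D .
\]
We give the unit ball \(\B\subset\C^n\subset\PP^n\) the K\"ahler form \(-\ii\,\partial\bar\partial\log(1-|\zeta|^2)\).

\begin{definition}\label{def:cone}
Let \(0<\beta_i<1\). A \emph{complex hyperbolic cone metric} on \((X,D)\) with angles \(2\pi\beta_i\) is a K\"ahler metric \(g\) on \(U\), for some \(Z\) as above, with two properties. It is locally holomorphically isometric to \(\B\). Near each point of \(D_i\cap X^\circ\), in coordinates with \(D_i=\{z^1=0\}\), it is uniformly equivalent to
\[
  |z^1|^{2\beta_i-2}|dz^1|^2+\sum_{a=2}^n|dz^a|^2 .
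\]
\end{definition}

No condition is imposed along \(Z\), where \(g\) may have deeper cone strata or cusps. The metric has a developing map and a holonomy representation,
\[
  \dev\colon\widetilde U\to\B,\qquad \rho\colon\pi_1(U)\to\PU(n,1).
\]
The image of \(\rho\) is usually not discrete. De Borbon \cite[Theorem~1.2 and Appendix~A]{dB26} determined the local form of \(\dev\): around each point of \(D_i\cap X^\circ\) there are coordinates \(w\), with \(D_i=\{w^1=0\}\), in which
\begin{equation}\label{eq:normal-form}
  \dev(w)=\bigl((w^1)^{\beta_i},w^2,\dots,w^n\bigr)
\end{equation}
up to an isometry of \(\B\). Thus \(\rho\) sends a \emph{meridian} of \(D_i\), that is, a small loop around it, to a complex reflection of angle \(2\pi\beta_i\).

This paper identifies the multivalued map \(\dev\) globally. In the examples of Picard, Deligne--Mostow \cite{DM86} and Thurston \cite{Thu98} with rational weights, its coordinates are the periods of a differential on a cyclic cover of \(\PP^1\). Many other examples were found without periods: from Dunkl connections \cite{CHL05}, from fundamental domains \cite{DPP16}, or from equality in the Miyaoka--Yau inequality \cite{BHH87}. Our main result says that the classical description always applies.

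\begin{theorem}[Periods]\label{thm:main}
Let \(g\) be a complex hyperbolic cone metric on \((X,D)\), with \(n\ge2\) and all \(\beta_i\) rational. There are a CM field \(E\subset\C\), a finite \'etale cover \(U'\to U\), and a polarized abelian scheme \(\cA\to U'\) of relative dimension \((n+1)[E:\Q]/2\) with an action of \(\cO_E\), such that the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item On each fibre \(\cA_x\), the holomorphic \(1\)-forms \(\eta\) with \(e^*\eta=e\,\eta\) for all \(e\in\cO_E\) form a line.
\item Let \(\eta\) be a local holomorphic generator of these lines, and let \(\delta_0,\dots,\delta_n\) be a locally constant \(E\)-basis of \(H_1(\cA_x,\Q)\). Up to a projective transformation,
\begin{equation}\label{eq:periods}
  \dev(x)=\Bigl[\int_{\delta_0}\eta_x:\dots:\int_{\delta_n}\eta_x\Bigr].
\end{equation}
\item The K\"ahler form of \(g\) is \(-\ii\,\partial\bar\partial\log\|\eta\|^2\), where \(\|\cdot\|\) is the Hodge norm.
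\end{enumerate}
\end{theorem}

\begin{remark}
Rationality of the angles is necessary, because the local monodromy of an algebraic family is quasi-unipotent. So is the assumption \(n\ge2\), because hyperbolic metrics on surfaces move in families whose holonomy has transcendental traces. We do not treat zero or positive curvature, nor angles greater than \(2\pi\).
\end{remark}

Every ball quotient of finite volume is an example, with angles of the form \(2\pi/m\). For an arithmetic lattice the next statement is classical; its interest lies in the nonarithmetic case.

\begin{corollary}[Modular embeddings]\label{cor:lattices}
Let \(\Gamma\subset\SU(n,1)\) be a lattice, with \(n\ge2\). It has a torsion-free subgroup \(\Gamma_0\) of finite index with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The standard local system of rank \(n+1\) on \(\Gamma_0\backslash\B\) is a direct summand of \(R^1f_*\C\) for an abelian scheme \(f\colon\cA\to\Gamma_0\backslash\B\).
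\item After conjugation, \(\Gamma_0\) preserves a Hermitian form \(h\) and an \(\cO_E\)-lattice in \(E^{n+1}\), for a CM field \(E\subset\C\). For every embedding \(\sigma\colon E\to\C\) there is an equivariant holomorphic map from \(\B\) to the bounded symmetric domain of \(\SU(h^\sigma)\).
\end{enumerate}
Moreover, for every \(\gamma\in\Gamma\), no Galois conjugate of an eigenvalue of \(\gamma\) is larger in modulus than the spectral radius of \(\gamma\).
\end{corollary}

The maps in (ii) together form a modular embedding in the sense of Cohen and Wolfart: a holomorphic embedding of \(\B\) into the symmetric domain of an arithmetic group containing \(\Gamma_0\).

Theorem~\ref{thm:main} rests on two results. The first is a rigidity theorem for cone metrics.

\begin{theorem}[Rigidity]\label{thm:rigidity}
Let \(g\) be as in Theorem~\ref{thm:main}. A class in \(H^1\bigl(\pi_1(U),\mathfrak{su}(n,1)_\rho\bigr)\) that vanishes on the meridians of \(D_1,\dots,D_N\) is zero.
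\end{theorem}

The second concerns local systems whose rank is small compared with the dimension of the base. Call a local system on a smooth variety \(M\) \emph{big} if, for very general \(x\in M\), it has infinite monodromy along every nonconstant morphism from a smooth connected algebraic curve whose image contains \(x\).

\begin{theorem}[Small rank]\label{thm:small-rank}
Let \(M\) be a smooth connected quasi-projective variety of dimension \(n\). Let \(\V\) be a big complex local system on \(M\) of rank \(r\), where \(2\le r\le n+1\), whose monodromy group is Zariski dense in \(\SL_r(\C)\). Suppose that the traces of the monodromy are algebraic integers, and that every Galois conjugate of \(\V\) underlies a polarizable complex variation of Hodge structure. Then \(\V\) is a direct summand of \(R^1f_*\C\) for an abelian scheme \(f\colon\cA\to M\).
\end{theorem}

\begin{remark}[Earlier work]
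Simpson \cite{Sim92} conjectured that rigid local systems are of geometric origin. This is known on the punctured line \cite{Kat96} and in rank two \cite{CS08}. Langer and Simpson \cite{LS18} proved it for integral local systems of rank three on projective varieties. Together with the integrality theorem of Esnault and Groechenig \cite{EG18}, their result gives Corollary~\ref{cor:lattices}(i) for cocompact lattices when \(n=2\). For nonarithmetic lattices in any dimension, Baldi and Ullmo \cite{BU23} showed that the standard local system is a summand of an integral variation of Hodge structure. The corollary adds that this variation can be taken of weight one, and therefore comes from geometry. Cohen and Wolfart \cite{CW90,CW93} constructed modular embeddings for triangle groups and for Deligne--Mostow groups. I know of no earlier proof of the corollary for general lattices, or of Theorems~\ref{thm:main} and~\ref{thm:rigidity} for general cone metrics.
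\end{remark}

\subsection*{Outline}

Section~\ref{sec:dense} shows that the holonomy is Zariski dense and big. Section~\ref{sec:rigidity} proves Theorem~\ref{thm:rigidity}; this is where the normal form \eqref{eq:normal-form} and the inequalities \(\beta_i<1\) do their work. Section~\ref{sec:conjugates} deduces that the holonomy is integral and that its Galois conjugates are variations of Hodge structure. Section~\ref{sec:small-rank}, which is independent of the preceding ones, shows that each of these variations has at most two nonzero Hodge numbers and proves Theorem~\ref{thm:small-rank}. Section~\ref{sec:proofs} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:lattices}.

\section{The holonomy is Zariski dense and big}\label{sec:dense}

In Sections~\ref{sec:dense}--\ref{sec:conjugates} we fix a metric \(g\) as in Theorem~\ref{thm:main}. A \emph{test curve} is the intersection \(C\) of \(n-1\) general members of a very ample linear system on \(X\). It is smooth and compact, and it lies in \(X^\circ\) because \(Z\) has codimension at least two. It meets every \(D_i\), and does so transversally. We write \(C^\circ=C\setminus D\). By the Lefschetz theorem \cite[Part~II, \S5.1]{GM88}, the map \(\pi_1(C^\circ)\to\pi_1(U)\) is surjective.

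\begin{lemma}\label{lem:dense}
The image of \(\rho\) is Zariski dense in \(\PGL_{n+1}(\C)\).
\end{lemma}

\begin{proof}
Otherwise the image lies in a proper real algebraic subgroup of \(\PU(n,1)\). It then fixes a point of \(\partial\B\) or preserves a proper totally geodesic submanifold \(P\subset\B\), which may be a point \cite[\S4.4]{CG74}. In the first case let \(\psi\) be a Busemann function at the fixed point. In the second let \(\psi=(1+d(\cdot,P)^2)^{1/2}\). In both cases \(\psi\) is smooth and plurisubharmonic, it is strictly plurisubharmonic on a dense open set, and \(d\psi\) is bounded and invariant under the holonomy.

Hence \(\alpha=\ii\,\bar\partial(\psi\circ\dev)\) descends to a \(1\)-form on \(U\) that is bounded with respect to \(g\). On a suitable test curve, \(d\alpha\) is nonnegative and not identically zero. The \(g\)-length of a small circle around a puncture of \(C^\circ\) tends to zero with its radius. Stokes' theorem therefore gives \(\int_{C^\circ}d\alpha=0\), a contradiction.
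\end{proof}

\begin{lemma}\label{lem:big}
If \(S\to U\) is a nonconstant morphism from a smooth connected algebraic curve, then \(\rho(\pi_1(S))\) is infinite.
\end{lemma}

\begin{proof}
Otherwise \(\dev\) induces a holomorphic map from a finite \'etale cover of \(S\) to \(\B\). This map is nonconstant because \(\dev\) is a local biholomorphism. But bounded holomorphic functions on an algebraic curve are constant.
\end{proof}

The meridians have holonomy of finite order. By a theorem of Kashiwara \cite[Theorem~3.1]{Kas81}, quasi-unipotence in codimension one on a normal variety implies quasi-unipotence along every holomorphic arc. We obtain the following.

\begin{lemma}\label{lem:quasi-unipotent}
Let \(\Delta\) be a disc and let \(\Delta\to X\) be a holomorphic map sending \(\Delta\setminus\{0\}\) into \(U\). The holonomy around the origin is quasi-unipotent.
\end{lemma}

\section{The holonomy is rigid}\label{sec:rigidity}

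\subsection{The adjoint variation of Hodge structure}

Let \(\W\) be the real local system on \(U\) with fibre \(\mathfrak{su}(n,1)\) and monodromy \(\operatorname{Ad}\rho\), and let \((\cW,\nabla)\) be the associated flat holomorphic bundle. We regard its fibre \(\mathfrak{sl}_{n+1}(\C)\) as the space of holomorphic vector fields on \(\PP^n\). At a point \(x\), let \(F^p\cW\) consist of the fields that vanish to order at least \(p+1\) at \(\dev(x)\). Then
\[
  0=F^2\subset F^1\subset F^0\subset F^{-1}=\cW .
\]
This filtration is pulled back from the homogeneous variation on \(\B\). It makes \(\W\) a variation of real Hodge structure of weight zero, polarized by the Killing form.

Write \(T\) for the holomorphic tangent bundle. In affine coordinates centred at \(\dev(x)\), a projective vector field has the form \(\zeta\mapsto v+A\zeta+\xi(\zeta)\zeta\). Since \(\dev\) is a local biholomorphism, this identifies
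\begin{equation}\label{eq:graded}
  \gr^{-1}\cW=T,\qquad \gr^0\cW=\End T,\qquad \gr^1\cW=\Omega^1 .
\end{equation}
Differentiating with respect to the centre of the coordinates, we find that the maps \(\theta_v\colon\gr^p\to\gr^{p-1}\) induced by \(\nabla_v\) are
\begin{equation}\label{eq:higgs}
  \theta_v(A)=-Av,\qquad \theta_v(\xi)=-\xi(v)\Id-v\otimes\xi .
\end{equation}

Choose a resolution \(Y\to X\) that is an isomorphism over \(X^\circ\) and for which \(B=Y\setminus U\) is a simple normal crossing divisor. By Lemma~\ref{lem:quasi-unipotent}, \(\W\) has quasi-unipotent monodromy around \(B\). Let \(\overline\cW\) be Deligne's extension of \(\cW\) to \(Y\), whose residues have eigenvalues in \([0,1)\). The Hodge filtration extends to a filtration of \(\overline\cW\) by subbundles. Put
\[
  \cK^q=\Omega^q_Y(\log B)\otimes\overline\cW,\qquad
  F^p\cK^q=\Omega^q_Y(\log B)\otimes F^{p-q}\overline\cW .
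\]
We work in the analytic topology. The following facts hold for every polarizable variation of real Hodge structure of weight zero with quasi-unipotent local monodromy. See \cite{Zuc79} for curves and \cite{Sai90}, in particular \S3.11, for the general case.

\begin{theorem}[Zucker, Saito]\label{thm:hodge}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item The complex \((\cK^\bullet,\nabla)\) is quasi-isomorphic to \(Rj_*\W_\C\), where \(j\colon U\to Y\) is the inclusion. Its filtration \(F\) induces the Hodge filtration of a real mixed Hodge structure on \(H^k(U,\W)\), and
\[
  \Gr^p_FH^k(U,\W_\C)=\HH^k(Y,\Gr^p_F\cK^\bullet).
\]
\item Restriction to a smooth curve transverse to \(B\) is a morphism of mixed Hodge structures.
\item If \(Y\) is a curve, the classes in \(H^1(U,\W)\) that vanish on small loops around the punctures form a pure Hodge substructure of weight one.
\end{enumerate}
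\end{theorem}

\subsection{The graded complex along the cone divisor}

\begin{lemma}\label{lem:local}
Over \(X^\circ\), the differential of the two-term complex
\[
  \Gr^0_F\cK^\bullet=\bigl[\,\gr^0\overline\cW\longrightarrow\Omega^1(\log D)\otimes\gr^{-1}\overline\cW\,\bigr]
\]
is injective, and its cokernel \(\mathcal Q\) is the tangent bundle of \(D\cap X^\circ\). For every local section \(u\) of \(\overline\cW\), the image of \(\nabla u\) in \(\mathcal Q\) is zero.
\end{lemma}

\begin{proof}
On \(U\) the differential is an isomorphism by \eqref{eq:higgs}. Near a point of \(D_i\cap X^\circ\) use the coordinates of \eqref{eq:normal-form}, and write \(z=w^1\), \(\beta=\beta_i\) and \(\partial_a=\partial/\partial w^a\) for \(a\ge2\).

The local monodromy is a linear rotation of \(\B\). Hence \(\overline\cW\) has a frame of sections \(z^\alpha e\), where \(e\) is a flat multivalued eigensection and \(\alpha\in[0,1)\). It follows that \(\overline\cW\) is the sheaf of single-valued holomorphic sections whose coefficients in a flat frame are bounded. Taking the Taylor expansion of a vector field at \(\dev(x)\) gives a holomorphic splitting of the Hodge filtration. This splitting is bounded with bounded inverse, and it is single-valued because the monodromy is linear. So the graded pieces of \(\overline\cW\) are the sheaves of \(g\)-bounded holomorphic sections of the bundles \eqref{eq:graded}.

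The norm of \(\partial_z\) is comparable to \(|z|^{\beta-1}\), and \(0<\beta<1\). Therefore \(\gr^{-1}\overline\cW\) has the frame \(z\partial_z,\ \partial_a\), and \(\gr^0\overline\cW\) has the frame
\[
  dz\otimes\partial_z,\qquad dw^b\otimes z\partial_z,\qquad dw^b\otimes\partial_a,\qquad dz\otimes\partial_a .
\]
On the other hand, \(\Omega^1(\log D)\otimes\gr^{-1}\overline\cW\) has the frame
\[
  dz\otimes\partial_z,\qquad dw^b\otimes z\partial_z,\qquad dw^b\otimes\partial_a,\qquad \frac{dz}{z}\otimes\partial_a .
\]
By \eqref{eq:higgs} the differential is minus the inclusion. The cokernel is thus \(TD\), and the quotient map sends a form \(\eta\) to the \(\partial_a\)-components of \(\eta(z\partial_z)\) along \(D\).

Finally, for \(\phi\) holomorphic and \(\alpha\in[0,1)\),
\[
  \nabla_{z\partial_z}(\phi z^\alpha e)=z^\alpha(\alpha\phi+z\partial_z\phi)\,e ,
\]
which tends to zero as \(z\to0\). Since the \(\partial_a\) have norm bounded below and are asymptotically orthogonal to \(\partial_z\), the image of \(\nabla u\) in \(\mathcal Q\) vanishes.
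\end{proof}

\subsection{Proof of the rigidity theorem}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Let \(H=H^1(U,\W)=H^1(\pi_1(U),\mathfrak{su}(n,1)_\rho)\), and let \(K\subset H\) be the subspace of classes that vanish on the meridians. Fix a test curve \(C\). The restriction \(H\to H^1(C^\circ,\W)\) is injective, since \(\pi_1(C^\circ)\to\pi_1(U)\) is onto. As \(C\) meets every \(D_i\), the space \(K\) is the preimage of the substructure in Theorem~\ref{thm:hodge}(iii). Hence \(K\) is a pure Hodge structure of weight one:
\[
  K_\C=\bigoplus_pK^{p,1-p},\qquad \overline{K^{p,1-p}}=K^{1-p,p}.
\]
It suffices to prove that \(K^{p,1-p}=0\) for \(p\ge2\) and for \(p=0\).

\emph{The case \(p\ge2\).} We show that \(F^2H_\C=0\). The complex \(F^2\cK^\bullet\) starts in degree one, so a class in \(F^2H_\C\) is represented by a global section \(\eta\) of \(\Omega^1(\log B)\otimes F^1\overline\cW\) with \(\nabla\eta=0\). On \(U\), write \(\eta_v\in\Omega^1\) for its value on \(v\in T\). Reducing \(\nabla\eta=0\) modulo \(F^1\) and using \eqref{eq:higgs} gives
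\[
  \bigl(\eta_w(v)-\eta_v(w)\bigr)\Id+v\otimes\eta_w-w\otimes\eta_v=0
  \qquad\text{for all }v,w .
\]
Taking the trace gives \((n+1)(\eta_w(v)-\eta_v(w))=0\), and so \(v\otimes\eta_w=w\otimes\eta_v\). Since \(n\ge2\), we may take \(v\) and \(w\) linearly independent, and \(\eta=0\).

\emph{The case \(p=0\).} Let \(c\in K^{0,1}\), and lift it to \(\tilde c\in\HH^1(Y,F^0\cK^\bullet)\). By Lemma~\ref{lem:local}, the image of \(\tilde c\) in \(\HH^1(X^\circ,\Gr_F^0\cK^\bullet)\) is a section \(s\in H^0(X^\circ,\mathcal Q)\).

Near a point of \(D\cap X^\circ\), the class \(\tilde c\) is represented by a closed section \(\eta\) of \(\cK^1\), and \(s\) is the image of \(\eta\). The local fundamental group is generated by a meridian, on which \(c\) vanishes. By Theorem~\ref{thm:hodge}(i), we therefore have \(\eta=\nabla u\) locally, with \(u\) a section of \(\overline\cW\). Lemma~\ref{lem:local} gives \(s=0\).

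Since \(C\subset X^\circ\), the map
\[
  \Gr^0_FH_\C\longrightarrow\Gr^0_FH^1(C^\circ,\W_\C)
\]
factors through \(\HH^1(X^\circ,\Gr^0_F\cK^\bullet)\), so it kills the class of \(c\). But this map is injective, because morphisms of mixed Hodge structures are strict. Hence \(c\in F^1K_\C\cap K^{0,1}=0\).
\end{proof}

\begin{remark}[Related rigidity theorems]
For lattices, Theorem~\ref{thm:rigidity} amounts to the infinitesimal rigidity of Weil \cite{Wei62} and Raghunathan; see also Calabi--Vesentini \cite{CV60}. The Hodge-theoretic approach to such vanishing theorems goes back to Zucker \cite{Zuc81}. For real hyperbolic cone \(3\)-manifolds, the analogous statement is the theorem of Hodgson and Kerckhoff \cite{HK98}. The proof above needs no information along \(Z\) because the exceptional divisors of \(Y\) are disjoint from the test curve.
\end{remark}

\section{The Galois conjugates of the holonomy}\label{sec:conjugates}

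Let \(\widetilde\Gamma\subset\SU(n,1)\) be the preimage of \(\rho(\pi_1(U))\). It is finitely generated, so by Selberg's lemma it has a torsion-free normal subgroup \(\Gamma_0\) of finite index. We fix any such subgroup and put \(G=\widetilde\Gamma/\Gamma_0\). The group \(\Gamma_0\) maps isomorphically onto its image in \(\PU(n,1)\). Let \(U'\to U\) be the finite Galois cover determined by this image, and let \(M\) be the normalization of \(X^\circ\) in \(U'\).

Let \(m_i\) be the order of \(e^{2\pi\ii\beta_i}\). Since \(\Gamma_0\) is torsion-free, \(M\to X^\circ\) is ramified to order exactly \(m_i\) over \(D_i\). Thus \(M\) is a smooth quasi-projective variety, with local coordinates \((t,w^2,\dots,w^n)\) in which \(t^{m_i}=w^1\). The representation \(\pi_1(U')\to\Gamma_0\) kills the meridians of \(M\setminus U'\), so it defines a local system \(\V\) of rank \(n+1\) on \(M\). By Lemmas~\ref{lem:dense} and~\ref{lem:big}, \(\V\) is big and its monodromy is Zariski dense in \(\SL_{n+1}(\C)\).

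By \eqref{eq:normal-form}, the developing map reads \((t^{m_i\beta_i},w^2,\dots,w^n)\) in these coordinates, so it is holomorphic on the universal cover of \(M\). It defines a holomorphic line subbundle
\begin{equation}\label{eq:line}
  L\subset\V\otimes\cO_M
\end{equation}
on which the flat Hermitian form is negative. The line \(L\) and its orthogonal complement make \(\V\) a polarized complex variation of Hodge structure, with Hodge numbers \(1\) and \(n\).

We use the following two theorems, each in a special case. We write \(\End_0\) for traceless endomorphisms.

\begin{theorem}\label{thm:rigid-systems}
Let \(\V'\) be an irreducible complex local system with trivial determinant on a smooth connected quasi-projective variety \(M'\), and suppose that \(H^1(M',\End_0\V')=0\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item \textup{(Simpson \cite{Sim92}, Mochizuki \cite[Theorem~10.5]{Moc06}; see \cite[\S4.3]{LL24}.)} \(\V'\) underlies a polarizable complex variation of Hodge structure.
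\item \textup{(Esnault--Groechenig \cite[Theorem~1.1]{EG18}.)} If \(\V'\) has quasi-unipotent monodromy at infinity, then it is defined over the ring of integers of a number field.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:rigidity} does not give \(H^1(M,\End_0\V)=0\), since the cone angles on \(M\) may exceed \(2\pi\). We therefore apply Theorem~\ref{thm:rigid-systems} on an auxiliary variety that remembers the group \(G\).

\begin{proposition}\label{prop:conjugates}
The traces of the monodromy of \(\V\) are algebraic integers, and every Galois conjugate of \(\V\) underlies a polarizable complex variation of Hodge structure.
\end{proposition}

\begin{proof}
Let \(R\) be the open subset of the sum of two copies of the regular representation of \(G\) on which \(G\) acts freely. Its complement is a finite union of linear subspaces of codimension at least two, so \(R\) is simply connected. Let \(\widehat M\to M\) be the covering with group \(\Gamma_0\). The group \(\widetilde\Gamma\) acts on \(\widehat M\) through \(\rho(\pi_1(U))\) and on \(R\) through \(G\), and its action on the product is free. Thus
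\[
  M'=\widetilde\Gamma\backslash(\widehat M\times R)=G\backslash(M\times R)
\]
is a smooth quasi-projective variety. It carries an irreducible local system \(\V'\) with monodromy group \(\widetilde\Gamma\), whose pullback to \(M\times R\) is the pullback of \(\V\). We have
\[
  H^1(M',\End_0\V')=H^1(M,\End_0\V)^G\ \subset\ H^1(U',\End_0\V)^G=H^1(U,\W_\C).
\]
A class in this subspace vanishes on the \(m_i\)-th power of a meridian of \(D_i\). It then vanishes on the meridian itself, since restriction to a subgroup of finite index is injective on cohomology with complex coefficients. By Theorem~\ref{thm:rigidity}, \(H^1(M',\End_0\V')=0\). The same vanishing holds for every Galois conjugate of \(\V'\).

To check quasi-unipotence at infinity, take an algebraic curve in \(M'\) that meets the open subset lying over \(U\). After deleting finitely many points it maps to \(U\), and this map extends to a map from the completed curve to \(X\). By Lemma~\ref{lem:quasi-unipotent}, the projective monodromy of \(\V'\) at the punctures is quasi-unipotent. Since the determinant is trivial, so is the linear monodromy.

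Now apply Theorem~\ref{thm:rigid-systems}(ii) to \(\V'\) and Theorem~\ref{thm:rigid-systems}(i) to its conjugates, and pull back along \(M\times\{a\}\to M'\) for some \(a\in R\).
\end{proof}

\section{Variations of Hodge structure of small rank}\label{sec:small-rank}

In this section \(M\) is any smooth connected quasi-projective variety of dimension \(n\). For a local system \(\V\) on \(M\), we give \(\cV=\V\otimes\cO_M\) Deligne's algebraic structure, for which the flat connection \(\nabla\) is algebraic.

\subsection{The Gauss map of a line subbundle}

A line subbundle \(L\subset\cV\) defines a multivalued map to \(\PP^{r-1}\), by reading \(L\) in a flat frame. We call it the \emph{Gauss map} of \(L\). Its differential is the homomorphism \(T\to\Hom(L,\cV/L)\) induced by \(\nabla\).

\begin{proposition}\label{prop:gauss}
Let \(\V\) be a big local system of rank \(r\ge2\) on \(M\), with monodromy Zariski dense in \(\SL_r(\C)\). Let \(L\subset\cV\) be an algebraic line subbundle, defined over a nonempty Zariski open subset of \(M\). Then the Gauss map of \(L\) has generic rank \(\min(n,r-1)\).
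\end{proposition}

\begin{proof}
Shrinking \(M\) does not change the monodromy group, so we may assume that \(L\) is defined on \(M\) and that its Gauss map has constant rank \(k\). Suppose that \(k<n\) and \(k<r-1\). We will find a curve with finite monodromy through every point of \(M\).

Let \(\cP\to M\) be the algebraic principal \(\PGL_r(\C)\)-bundle of projective frames \(p\colon\PP(\cV_x)\to\PP^{r-1}\). The connection defines an algebraic foliation of \(\cP\) by \emph{horizontal leaves}, which are permuted transitively by \(\PGL_r(\C)\). The morphism
\[
  \Psi\colon\cP\to\PP^{r-1},\qquad \Psi(p)=p(L_x),
\]
is equivariant, and its restriction to a leaf is the Gauss map. For \(p\in\cP\), let \(\Sigma_p\) be the image under \(\Psi\) of the germ at \(p\) of the leaf through \(p\). It is a smooth germ of dimension \(k\). Fix \(p\), and let \(\Lambda\) be its leaf.

\emph{Step 1: no nonzero \(\xi\in\mathfrak{sl}_r(\C)\) is tangent to \(\Sigma_p\).} Let \(\mathfrak h\) be the space of those \(\xi\) whose vector field on \(\PP^{r-1}\) is tangent to \(\Sigma_p\) at all of its points. By analytic continuation, \(\xi\in\mathfrak h\) if and only if \(\xi_{\Psi(q)}\in d\Psi(T_q\Lambda)\) for all \(q\in\Lambda\). So \(\mathfrak h\) is invariant under the stabilizer of \(\Lambda\). This stabilizer is the projective monodromy group, which is Zariski dense. Therefore \(\mathfrak h\) is an ideal of \(\mathfrak{sl}_r(\C)\). It is a proper ideal because \(k<r-1\), so \(\mathfrak h=0\).

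\emph{Step 2: the jets of \(\Sigma_q\) are rational functions of \(q\).} Choose affine coordinates \((y,u)\in\C^k\times\C^{r-1-k}\) centred at \(\Psi(p)\), such that \(\Sigma_p\) is tangent to \(\{u=0\}\). We also write \(y\) and \(u\) for their pullbacks by \(\Psi\). For \(q\) near \(p\), the germ \(\Sigma_q\) is a graph \(u=f_q(y)\). Choose horizontal rational vector fields \(\partial_1,\dots,\partial_k\) on \(\cP\), regular at \(p\), with \(\partial_ay^b=\delta_a^b\). Along each leaf \(u\) is a function of \(y\), so for every multi-index \(I\) the function
\[
  \phi_I(q)=\frac{\partial^{|I|}f_q}{\partial y^I}\bigl(y(q)\bigr)
\]
equals \(\partial^Iu\). In particular \(\phi_I\) is rational on \(\cP\) and regular at \(p\).

Let \(\mathcal N\) be the distribution of horizontal vectors killed by \(d\Psi\). It has rank \(n-k\ge1\). Near \(p\) it is annihilated by \(dy\) and by all the \(d\phi_I\).

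\emph{Step 3: the common kernel of \(dy\) and the \(d\phi_I\) at \(p\) is \(\mathcal N_p\).} Let \(\tau\in T_p\cP\) lie in this kernel, and let \(\xi\in\mathfrak{sl}_r(\C)\) be its vertical component. Take a path tangent to \(\tau\) of the form \(p_t=\exp(t\xi)\,q_t\), with \(q_t\in\Lambda\). Near \(\Psi(p)\), the translate \(\exp(t\xi)\Sigma_p\) is a graph \(u=f_t(y)\), and it contains \(\Sigma_{p_t}\). The derivative \(\dot f\) at \(t=0\) is the normal component of \(\xi\) along \(\Sigma_p\). Since \(dy(\tau)=0\),
\[
  0=d\phi_I(\tau)=\frac{\partial^{|I|}\dot f}{\partial y^I}(0)\qquad\text{for all }I .
\]
Thus \(\dot f=0\), and \(\xi=0\) by Step~1. So \(\tau\) is horizontal. It is killed by \(dy\) and by \(du=d\phi_0\), and hence lies in \(\mathcal N_p\).

\emph{Step 4: conclusion.} By Step~3 we can select finitely many of the functions \(y^a\) and \(\phi_I\) whose differentials have common kernel \(\mathcal N_p\) at \(p\). Near \(p\), their common kernel contains \(\mathcal N\) and cannot have larger dimension than it has at \(p\), so it equals \(\mathcal N\). Their common level set through \(p\) is therefore an algebraic subvariety that is smooth, horizontal and of dimension \(n-k\) near \(p\).

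Choose an irreducible algebraic curve through \(p\) in this level set, and let \(S\) be its normalization. The map \(S\to\cP\) is horizontal on an open subset, hence everywhere. So \(S\to M\) is nonconstant, and the pullback of \(\cP\) to \(S\) has a flat section. The monodromy of \(\V\) along \(S\) is then scalar, hence finite. Since \(p\) was arbitrary, \(\V\) is not big.
\end{proof}

\begin{corollary}\label{cor:two-steps}
Let \(\V\) be as in Proposition~\ref{prop:gauss}, with \(r\le n+1\). Let \(F\) be a filtration of \(\cV\) by algebraic subbundles with \(\nabla F^p\subset\Omega^1\otimes F^{p-1}\). If \(F^m\ne0\), then \(F^{m-1}=\cV\).
\end{corollary}

\begin{proof}
Choose an algebraic line subbundle \(L\subset F^m\) over a Zariski open set. The differential of its Gauss map takes values in \(\Hom(L,F^{m-1}/L)\). By Proposition~\ref{prop:gauss} it has generic rank \(r-1\). Hence \(F^{m-1}\) has rank \(r\).
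\end{proof}

\begin{remark}[Relation with functional transcendence]
Proposition~\ref{prop:gauss} is a statement of Ax--Schanuel type; compare \cite{BT19,BCFN21}. We gave a direct proof because this case is elementary. The idea that Griffiths transversality forces atypical intersections is due to Baldi, Klingler and Ullmo \cite{BKU24}. Khelifa \cite{Khe24} used it to bound the dimensions of images of period maps. The point here is that the resulting bound is decisive when the rank is at most \(n+1\).
\end{remark}

\subsection{Construction of the abelian scheme}

Given Corollary~\ref{cor:two-steps}, the construction follows Simpson \cite[\S4]{Sim92}; see also \cite{CS08,LS18}. We include it because we need its precise outcome.

\begin{proof}[Proof of Theorem~\ref{thm:small-rank}]
\emph{The field and the lattice.} The traces of the monodromy generate a number field \(E_0\), because \(\pi_1(M)\) is finitely generated. Every conjugate of \(\V\) preserves a nondegenerate Hermitian form. Therefore
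\[
  \overline{\sigma(\tr\gamma)}=\sigma(\tr\gamma^{-1})
\]
for every \(\gamma\) and every embedding \(\sigma\colon E_0\to\C\). So \(E_0\) is stable under complex conjugation, which commutes with all its embeddings. In other words, \(E_0\) is totally real or CM.

As \(\V\) is irreducible with integral traces, the monodromy group spans a central simple algebra over \(E_0\), and its \(\cO_{E_0}\)-span is an order \cite[\S2]{Bas80}. A central simple algebra over a number field is split by a cyclotomic extension. Hence \(\V\) comes from a local system \(\V_E\) over a CM field \(E\subset\C\), and \(\V_E\) contains a local system \(\V_\Z\) of \(\cO_E\)-lattices. The conjugate and the dual of \(\V_E\) have the same character. So \(\V_E\) carries a nondegenerate flat Hermitian form \(h\), unique up to a scalar.

\emph{The Hodge types.} For \(\sigma\colon E\to\C\) put \(\V_\sigma=\V_E\otimes_\sigma\C\). This is a Galois conjugate of \(\V\). It is big, its monodromy is Zariski dense, and by hypothesis it underlies a polarizable variation. By Borel's lemma \cite[Lemma~4.5]{Sch73}, the eigenvalues of the local monodromy at infinity have modulus one for every \(\sigma\). They are algebraic integers, hence roots of unity. By Schmid's nilpotent orbit theorem \cite[\S4]{Sch73}, the Hodge filtration of \(\V_\sigma\) is then algebraic.

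Corollary~\ref{cor:two-steps} now shows that \(\V_\sigma\) has at most two nonzero Hodge numbers, in adjacent degrees. After renumbering, its Hodge decomposition is
\[
  V_\sigma^{1,0}\oplus V_\sigma^{0,1},
\]
where \(V^{1,0}_\sigma\) is a holomorphic subbundle and one summand may be zero. By irreducibility, the polarization of \(\V_\sigma\) is a real multiple of \(h^\sigma\). So the two summands are \(h^\sigma\)-orthogonal, and \(h^\sigma\) is definite on them with opposite signs.

\emph{The polarization.} Choose a CM type \(\Phi\) of \(E\) containing the given embedding. Keep the above decompositions for \(\sigma\in\Phi\), and define
\[
  V^{1,0}_{\bar\sigma}=\overline{V^{0,1}_\sigma},\qquad V^{0,1}_{\bar\sigma}=\overline{V^{1,0}_\sigma}.
\]
The bundle \(V^{1,0}_{\bar\sigma}\) is holomorphic, because \(V^{0,1}_\sigma\) is the orthogonal complement of a holomorphic subbundle. Since \(\V_\Z\otimes_\Z\C=\bigoplus_\sigma\V_\sigma\), we obtain an integral variation of Hodge structure of type \((1,0)+(0,1)\) on \(\V_\Z\), preserved by \(\cO_E\).

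By weak approximation there is \(\lambda\in E\), with \(\bar\lambda=-\lambda\), such that for every \(\sigma\in\Phi\) the form \(\ii\,\sigma(\lambda)h^\sigma\) is positive on \(V^{1,0}_\sigma\) and negative on \(V^{0,1}_\sigma\). The form
\[
  Q=\operatorname{Tr}_{E/\Q}(\lambda h)
\]
is flat and alternating, and \(Q(v,\bar w)=\sigma(\lambda)h^\sigma(v,w)\) for \(v,w\in\V_\sigma\). So a positive multiple of \(Q\) is an integral polarization. By \cite[Rappel~4.4.3]{Del71}, we have \(\V_\Z=R^1f_*\Z\) for a polarized abelian scheme \(f\colon\cA\to M\) with an action of \(\cO_E\). The local system \(\V\) is the summand of \(R^1f_*\C\) on which \(E\) acts through the given embedding.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let \(U'\subset M\) and \(\V\) be as in Section~\ref{sec:conjugates}. By Proposition~\ref{prop:conjugates}, Theorem~\ref{thm:small-rank} applies with \(r=n+1\). In its proof we use, for the given embedding of \(E\), the variation \eqref{eq:line}, so that \(V^{1,0}=L\). The resulting abelian scheme has relative dimension \((n+1)[E:\Q]/2\).

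The forms \(\eta\) with \(e^*\eta=e\,\eta\) are the elements of \(H^{1,0}(\cA_x)\cap\V_x=L_x\). This proves (i).

If \(v\in\V_x\) vanishes on \(\delta_0,\dots,\delta_n\), then it vanishes on their \(E\)-span, so \(v=0\). Integration over the \(\delta_j\) therefore gives a flat linear coordinate system on \(\V\). Since \(\dev\) is the Gauss map of \(L\), this proves (ii).

In a flat frame in which the Hermitian form of \(\V\) is standard, \(\eta\) is a nowhere vanishing holomorphic multiple of \((1,\dev)\). The Hodge norm on \(L\) is a constant multiple of this form. Thus \(\|\eta\|^2=|\phi|^2(1-|\dev|^2)\) with \(\phi\) holomorphic and nowhere zero, which proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lattices}]
The quotient \(\Gamma\backslash\B\) becomes a normal projective variety \(X\) after adding its finitely many cusps. This is due to Baily and Borel in the arithmetic case. In general it follows from Mok's theorem \cite{Mok12}, applied to a torsion-free normal subgroup of finite index.

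Let \(D\) be the closure of the image of the mirrors of the complex reflections in \(\Gamma\). Let \(Z\) contain the cusps, the singular loci of \(X\) and \(D\), and the images of the fixed loci of codimension at least two. The metric of \(\B\) descends to a complex hyperbolic cone metric on \((X,D)\), with angles of the form \(2\pi/m\). Its holonomy group is the image of \(\Gamma\) in \(\PU(n,1)\). In Section~\ref{sec:conjugates} choose \(\Gamma_0\subset\Gamma\). Then \(M\) is the complement in \(\Gamma_0\backslash\B\) of a subvariety of codimension at least two, and \(\V\) is the standard local system.

For each \(\sigma\), the subbundle \(V^{1,0}_\sigma\) defines an equivariant holomorphic map
\[
  f_\sigma\colon\widehat M\to\mathcal D_\sigma .
\]
Here \(\widehat M\subset\B\) is the preimage of \(M\), and \(\mathcal D_\sigma\) is the bounded symmetric domain of maximal \(h^\sigma\)-definite subspaces of the appropriate sign. It is a point if \(h^\sigma\) is definite. The domain \(\mathcal D_\sigma\) is the unit ball for the operator norm in a space of matrices. So \(f_\sigma\) extends to \(\B\) by the Riemann extension theorem, and the extension takes values in \(\mathcal D_\sigma\) by the maximum principle. This proves (ii). It also shows that the polarized variation \(\V_\Z\) extends over \(\Gamma_0\backslash\B\), which gives (i) by \cite[Rappel~4.4.3]{Del71}.

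For the last assertion we may replace \(\gamma\) by a power and assume that \(\gamma\in\Gamma_0\). A point \(x\) of the domain of \(\SU(p,q)\) determines a positive definite norm on \(\C^{p+q}\). For \(a\in\SU(p,q)\), the Kobayashi distance from \(x\) to \(ax\) is \(\log\|a\|_x\), where \(\|\cdot\|_x\) is the corresponding operator norm. Holomorphic maps do not increase this distance. Hence, for \(x\in\B\) and \(k\ge1\),
\[
  \|\sigma(\gamma)^k\|_{f_\sigma(x)}\le\|\gamma^k\|_x .
\]
Taking \(k\)-th roots and letting \(k\to\infty\), we see that the spectral radius of \(\sigma(\gamma)\) is at most that of \(\gamma\). Every Galois conjugate of an eigenvalue of \(\gamma\) is an eigenvalue of some \(\sigma(\gamma)\), and this completes the proof.
\end{proof}

\begin{remark}
Over a Zariski open subset of \(U'\), general relative hyperplane sections cut out a family of smooth curves \(C_x\subset\cA_x\) for which \(H_1(C_x,\Z)\to H_1(\cA_x,\Z)\) is onto. The coordinates in \eqref{eq:periods} then become abelian integrals on a family of algebraic curves, as they are in \cite{DM86}.
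\end{remark}

\end{document}
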